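\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[round]{natbib}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\br}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\argmin}{\operatorname*{argmin}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\bf\LARGE Descent Methods for Convex Optimization Converge\\[.2cm] without the Kurdyka--{\L}ojasiewicz Inequality}

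\vspace*{.2in}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Convergence of the iterates of a descent method is usually proved with one of two tools: Fej\'er monotonicity, which needs an essentially fixed Euclidean geometry, or the Kurdyka--{\L}ojasiewicz inequality, which convex functions can violate. We show that convex problems in finite dimension need neither. First, we prove an inequality for nested convex sets in any $d$-dimensional normed space. If a path of length $\ell$ visits the sets in order and stays within distance $H$ of the last one, then the distances from each point to the next set sum to at most $1024d^3H^{\alpha}\ell^{1-\alpha}$, where $\alpha=2^{1-d}$. This exponent is optimal. The proof pairs Goldstein-type convex combinations of nearby normals with uniform averaging. Second, we deduce that for every closed convex function with a minimizer, the standard conditions of sufficient decrease and relative error force the iterates to have finite length and converge to a minimizer. This covers cyclic block proximal gradient descent, variable metric methods with unrelated consecutive metrics, and steepest descent in any norm. The same inequality shows that the generalized work function algorithm is competitive for chasing convex bodies and functions in every finite dimension.
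\end{abstract}

\section{Introduction}
Most practical descent methods do not follow the Euclidean gradient. They update one block of variables at a time~\citep{Tseng-2009,Beck-2013}, change the metric at every step~\citep{Combettes-2014}, measure steepness in another norm, or use inexact gradients. On convex problems, the objective values produced by these methods are well understood. Less is known about the iterates. When the minimizer is not unique, they could conceivably approach the solution set and drift along it forever.

Two arguments are commonly used to exclude this. The first shows that the distance to every minimizer is monotone up to summable errors. It applies to gradient descent~\citep{Burachik-1995}, and to variable metric methods when the changes of metric obey a summability condition~\citep{Combettes-2014}. The second uses an error bound or the Kurdyka--{\L}ojasiewicz (KL) inequality. \citet{Absil-2005} and \citet{Attouch-2013} isolated simple descent conditions under which this inequality makes a bounded sequence have finite length. Their conditions hold for a wide range of algorithms, including block methods~\citep{Bolte-2014}.

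Convexity, however, does not imply the KL inequality, even for smooth coercive functions in the plane~\citep{Bolte-2010}. Nor is the difficulty only technical: \citet{Bolte-2022} built smooth convex functions on which exact line search, exact block minimization and a Bregman gradient method fail to converge. Those examples lie outside the standard descent conditions, which leaves the following question.
\begin{quote}
\emph{Do the standard descent conditions imply convergence of the iterates for every convex function that has a minimizer?}
\end{quote}
To our knowledge, this has been open even for cyclic coordinate gradient descent with constant stepsizes on a smooth convex function.

There are two obstacles. (i) A step may make a large angle with the negative gradient, so it can move away from a minimizer. (ii) Without the KL inequality, no reparametrization of the objective value is available to pay for the length of a step. What remains is the geometry of the sublevel sets. Each step enters a smaller convex set, and on average its length is comparable to its distance from that set. We show that this information is enough.

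\paragraph{Contribution.} We answer the question affirmatively in every finite-dimensional normed space.
\begin{enumerate}
\item We bound the total depth by which nested convex sets can cut off a moving point, in terms of the length of its path (Theorem~\ref{thm:depth}). The exponent $2^{1-d}$ in the bound is optimal (Theorem~\ref{thm:sharp}).
\item We prove that the descent conditions of \citet{Attouch-2013} and \citet{Absil-2005} imply finite length for every closed convex function with a minimizer (Theorem~\ref{thm:descent}). Boundedness of the iterates is part of the conclusion. The length can be doubly exponential in $d$ (Theorem~\ref{thm:helix}).
\item We prove that the generalized work function algorithm is competitive for chasing arbitrary convex sets and functions (Theorem~\ref{thm:wfa}). \citet{Sitters-2014} had established this for chasing lines.
\end{enumerate}

\paragraph{Related Works.} The closest results concern self-contracted curves. \citet{Manselli-1991} bounded the length of Euclidean steepest descent curves of quasiconvex functions by averaging a support function over directions. \citet{Daniilidis-2015} extended this to self-contracted curves and proximal sequences. That argument uses the fact that the rest of the curve lies in an acute cone, which fails for oblique steps. Our replacement loosely resembles a result of \citet{Lin-2022}, who connected uniform smoothing with the subdifferential of \citet{Goldstein-1977} in order to analyze gradient-free methods for nonconvex problems. Appendix~\ref{app:related} gives further comparisons.

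\section{Preliminaries and Technical Background}
Throughout, $\|\cdot\|$ is an arbitrary norm on $\br^d$, $\|\cdot\|_*$ is its dual, and $\dist$ is measured in $\|\cdot\|$.

\subsection{Function classes and descent conditions}
We consider proper, lower semicontinuous, convex functions $f:\br^d\to\br\cup\{+\infty\}$ whose set of minimizers $X^\star$ is nonempty. We write $\partial f$ for the convex subdifferential.

\begin{definition}\label{def:descent}
Let $(x^k)_{k\ge0}$ be a sequence in the domain of $f$.
\begin{itemize}
\item[(A)] It satisfies \emph{condition} (A) if there are $a,b>0$, numbers $s_k\ge\|x^k-x^{k-1}\|$ and vectors $w^k\in\partial f(x^k)$ such that, for all $k\ge1$,
\[
f(x^k)+as_k^2\le f(x^{k-1}),\qquad \|w^k\|_*\le bs_k .
\]
\item[(B)] It satisfies \emph{condition} (B) if there is $\sigma>0$ such that, whenever $x^{k+1}\ne x^k$, some nonzero $w^k\in\partial f(x^k)$ satisfies
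\[
f(x^k)-f(x^{k+1})\ge\sigma\|w^k\|_*\|x^{k+1}-x^k\| .
\]
\end{itemize}
\end{definition}
With $s_k=\|x^k-x^{k-1}\|$, condition (A) consists of the sufficient decrease and relative error conditions of \citet{Attouch-2013}. Allowing larger $s_k$ is convenient for block methods. Condition (B) is the subgradient form of the descent condition of \citet{Absil-2005}.

\subsection{Nested convex sets and depth}
\begin{definition}\label{def:path}
A \emph{nested path} consists of closed convex sets $C_0\supseteq C_1\supseteq\dots\supseteq C_T$ and points $z_t\in C_t$. Its \emph{length}, \emph{total depth} and \emph{gap} are
\[
\ell=\sum_{t=1}^T\|z_t-z_{t-1}\|,\qquad S=\sum_{t=1}^T\dist(z_{t-1},C_t),\qquad H=\max_{0\le t\le T}\dist(z_t,C_T).
\]
\end{definition}
Clearly $S\le\ell$ and $H\le\ell$. For a descent method, $C_t$ will be the sublevel set of the $t$-th iterate. We use two textbook facts: Auerbach's lemma and the separation of a convex set from an open ball.

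\begin{proposition}\label{prop:basic}
(i) There are linear coordinates in which $\|x\|\le\|x\|_1\le d\|x\|$ for all $x$. (ii) If $C$ is nonempty, closed and convex and $z\notin C$, there is $n$ with $\|n\|_*=1$ such that $\ip{n}{y-z}\ge\dist(z,C)$ for all $y\in C$.
\end{proposition}

\subsection{Goldstein subdifferential and uniform smoothing}
For a Lipschitz function $f$, the Goldstein subdifferential $\partial_\delta f(x)$ is the convex hull of the generalized gradients at points within Euclidean distance $\delta$ of $x$. The uniform smoothing is $f_\delta(x)=\EE[f(x+\delta u)]$, with $u$ uniform on the Euclidean unit ball. \citet[Theorem~3.1]{Lin-2022} proved that $\nabla f_\delta(x)\in\partial_\delta f(x)$. In words, uniform averaging produces convex combinations of nearby gradients.

Our argument has a similar flavor, but runs in the opposite direction. Convex combinations of nearby normals fill a segment. A uniformly sampled coordinate value is attained on that segment with probability proportional to its extent. Progress certified by individual normals therefore survives uniform averaging, with a loss that we can compute. We prove the required statement directly in Lemma~\ref{lem:smooth}.

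\section{Main Results}
We begin with the geometric inequality, and then apply it to descent methods and to online chasing. All proofs are in the appendices.

\subsection{Linking total depth to length}
If all the separating hyperplanes had the same normal, their depths would add up to at most $H$. In general the normals vary, and we make them equal one coordinate at a time.

We group consecutive hyperplanes until the normal has turned by $\theta$. Each group certifies its total depth, up to a constant factor and an error of order $\theta$ times its length. It does so along a whole segment of convex combinations of its normals and the next one. We then sample one coordinate of the normal uniformly, and keep the groups whose segment contains the sampled value. For $\theta$ of order $S/\ell$, this fixes a coordinate at the price of squaring the ratio $S/\ell$. Normalization fixes one coordinate for free, so $d-1$ rounds suffice.

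\begin{theorem}\label{thm:depth}
Every nested path in a $d$-dimensional normed space satisfies
\[
S\le1024\,d^3\,H^{\alpha}\,\ell^{1-\alpha},\qquad \alpha=2^{1-d}.
\]
\end{theorem}
The repeated squaring cannot be avoided.

\begin{theorem}\label{thm:sharp}
Let $d\ge2$, $\alpha=2^{1-d}$, and let $N\ge2$ be an integer. With $R=N^{2^{d-1}}$, there is a nested path in $(\br^d,\|\cdot\|_1)$ with
\[
S\ge\tfrac14R^{2-\alpha},\qquad \ell\le3dR^2,\qquad H\le3dR .
\]
Consequently, in no norm on $\br^d$ does a bound $S\le CH^\beta\ell^{1-\beta}$ hold for all nested paths with $\beta\in(\alpha,1]$ and $C<\infty$.
\end{theorem}

\subsection{Descent methods}
Both descent conditions bound the length by a multiple of the total depth, up to an initial term. Theorem~\ref{thm:depth} says that the total depth grows sublinearly in the length. Together these bound the length. We write
\[
\Gamma_d(\kappa)=(2048\,d^3\kappa)^{2^{d-1}}.
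\]

\begin{theorem}\label{thm:descent}
Let $f:\br^d\to\br\cup\{+\infty\}$ be proper, lower semicontinuous and convex, with $X^\star\neq\emptyset$. Suppose that $(x^k)$ satisfies condition (A) or (B). Then $\sum_k\|x^k-x^{k-1}\|<\infty$, so the sequence converges and $H^\star=\sup_k\dist(x^k,X^\star)$ is finite. Moreover:
\begin{enumerate}
\item[(i)] Under (A), the length is at most $\max\{4s_1,\Gamma_d(b/a)H^\star\}$, the series $\sum_ks_k$ converges, and the limit is a minimizer.
\item[(ii)] Under (B), the length is at most $\Gamma_d(1/\sigma)H^\star$.
\end{enumerate}
\end{theorem}
\begin{remark}
Condition (B) permits arbitrarily short steps, so by itself it cannot make the limit a minimizer. The usual lower bound on the step does so; see Corollary~\ref{cor:line}.
\end{remark}
The doubly exponential dependence on the dimension occurs for actual descent sequences.

\begin{theorem}\label{thm:helix}
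Let $m\ge1$ and $N\ge2$ be integers, $d=2m+1$ and $\sigma=1/(2\pi(d+1)N)$. In Euclidean $\br^d$ there are a piecewise linear convex function and a nonconstant sequence satisfying (B) with constant $\sigma$, such that the sequence ends at a minimizer and its length is at least $\frac23N^{2^m}$ times its diameter.
\end{theorem}

\paragraph{Block and variable metric methods.} Split $x=(x_1,\dots,x_B)$ into blocks and use the Euclidean norm. Let $f(x)=g(x)+\sum_ih_i(x_i)$, where each $h_i$ is proper, lower semicontinuous and convex. Assume that $g$ is convex, that $\nabla g$ is $L$-Lipschitz, and that $\nabla_ig$ is $L_i$-Lipschitz in $x_i$.

\begin{algorithm}[!t]
\caption{Variable Metric Block Proximal Gradient Method}\label{alg:block}
\begin{algorithmic}[1]
\STATE \textbf{Input:} a point $x^0$ in the domain of $f$ and constants $a_0,M>0$.
\FOR{$t=0,1,2,\dots$}
\STATE Choose a block $i=i_t$ and a symmetric matrix $M_t$ with $(L_i/2+a_0)I\preceq M_t\preceq MI$.
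\STATE Set $x^{t+1}_i=\argmin_u\{h_i(u)+\ip{\nabla_ig(x^t)}{u-x^t_i}+\frac12\ip{M_t(u-x^t_i)}{u-x^t_i}\}$.
\STATE Leave the other blocks unchanged.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{corollary}\label{cor:block}
Suppose that $X^\star\ne\emptyset$ and that, for some $P$, every block is chosen at least once in any $P$ consecutive iterations. Then the iterates of Algorithm~\ref{alg:block} have finite length and converge to a minimizer.
\end{corollary}
The choice $h_i=0$ and $M_t=L_{i_t}I$, in cyclic order, gives the block coordinate gradient method analyzed by \citet{Beck-2013}. The choice $B=1$ gives the variable metric forward--backward method, with no relation imposed between $M_t$ and $M_{t+1}$.

\paragraph{Gradient-related methods.} Condition (B) covers the classical combination of an angle condition and the Armijo inequality.

\begin{corollary}\label{cor:line}
Let $f$ be convex and differentiable with $X^\star\neq\emptyset$. Let $x^{k+1}=x^k+v^k$, where $v^k=0$ if $\nabla f(x^k)=0$. Suppose that for some $c_1,c_2>0$ and all $k$,
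\[
\ip{\nabla f(x^k)}{v^k}\le-c_1\|\nabla f(x^k)\|_*\|v^k\|,\qquad f(x^{k+1})\le f(x^k)+c_2\ip{\nabla f(x^k)}{v^k}.
\]
Then $(x^k)$ has finite length. If also $\|v^k\|\ge c_3\|\nabla f(x^k)\|_*$ for some $c_3>0$, its limit is a minimizer.
\end{corollary}
When $\nabla f$ is $L$-Lipschitz, the hypotheses hold in the following two cases, as verified in Appendix~\ref{app:descent}.
\begin{enumerate}
\item Steepest descent in any norm with a constant stepsize $\eta\in(0,2/L)$. This includes greedy coordinate descent ($\ell_1$), scaled sign descent ($\ell_\infty$) and spectral descent (the operator norm).
\item The Euclidean iteration $v^k=-\eta g^k$, where $\|g^k-\nabla f(x^k)\|\le\rho\|\nabla f(x^k)\|$ for some $\rho<1$, and $0<\eta\le(1-\rho)/(L(1+\rho)^2)$. Any gradient-free estimator with this relative accuracy is allowed.
\end{enumerate}

\subsection{The generalized work function algorithm}
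In convex function chasing, a player starts at $x_0=0$. At time $t$ it sees a proper, lower semicontinuous, convex cost $f_t\ge0$, chooses $x_t$, and pays $f_t(x_t)+\|x_t-x_{t-1}\|$. Indicator functions give the convex body chasing problem of \citet{Friedman-1993}. The work function is defined by
\[
W_0(x)=\|x\|,\qquad W_t(x)=\min_y\{W_{t-1}(y)+f_t(y)+\|x-y\|\},
\]
and the offline optimum is $\OPT=\min_xW_T(x)$. For $\lambda\in(0,1)$, the generalized work function algorithm~\citep{Burley-1996,Sitters-2014} chooses
\begin{equation}\label{eq:wfa}
x_t\in\argmin_x\{W_{t-1}(x)+f_t(x)+\lambda\|x-x_{t-1}\|\}.
\end{equation}
The epigraphs of the work functions are nested, so Theorem~\ref{thm:depth} applies in dimension $d+1$.

\begin{theorem}\label{thm:wfa}
For every norm on $\br^d$, every $\lambda\in(0,1)$ and every finite request sequence, the total cost of~\eqref{eq:wfa} is at most
\[
\frac{4\,\Gamma_{d+1}(3)}{\lambda(1-\lambda)}\cdot\OPT .
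\]
\end{theorem}

\paragraph{Further discussions.} Theorem~\ref{thm:descent} gives no rate of convergence, and its proof depends on finite dimension. Theorem~\ref{thm:helix} concerns condition (B) as a whole, so a particular algorithm may have much shorter trajectories. Likewise, Theorem~\ref{thm:wfa} shows that a general-purpose algorithm is competitive, but its ratio is far above the optimal order $d$ reached by Steiner point methods.

\section{Conclusion}
In finite dimension, convexity can replace the KL inequality in the abstract convergence theory of descent methods. The reason is a sublinear bound on the total depth of a nested path, whose exponent we have determined exactly. It remains to find the worst-case length of specific methods such as cyclic coordinate descent, and the true competitive ratio of the generalized work function algorithm.

\appendix
\section{Further Related Work on Path Length and Chasing}\label{app:related}
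A curve is self-contracted if it never moves away from any of its later points. \citet{Stepanov-2017} proved that bounded self-contracted curves have finite length in every finite-dimensional normed space. \citet{Gupta-2021} and \citet{Bohm-2022} used self-contractedness to bound the length of Euclidean gradient and proximal gradient sequences. \citet{Daniilidis-2019} studied relaxations of this property. They obtained finite length for a relaxation parameter below $1/d$, and bounded curves of infinite length in $\br^3$ under a weaker cone condition. We impose no contraction property and allow any fixed ratio of length to depth. Instead we use the convexity of the nested sets.

For convex body chasing, \citet{Argue-2019} and \citet{Sellke-2019} obtained ratio $O(d)$ by averaging over directions through Steiner points. \citet{Christianson-2026} proved a matching $\Omega(d)$ lower bound in every norm. These results do not analyze the rule~\eqref{eq:wfa}. For that rule we know of the guarantee of \citet{Sitters-2014} for line requests, discussed also by \citet{Bienkowski-2019}, but of none for general convex requests in arbitrary dimension.

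\section{Proof of Theorem~\ref{thm:depth}}
By Proposition~\ref{prop:basic}(i), passing to the $\ell_1$ norm does not decrease $S$, and it multiplies each of $H$ and $\ell$ by at most $d$. It therefore suffices to prove
\begin{equation}\label{eq:l1}
S\le1024\,d^2H^\alpha\ell^{1-\alpha}
\end{equation}
with all distances in the $\ell_1$ norm. We use that norm throughout this appendix and assume $\ell>0$.

\subsection{Technical lemmas}
A \emph{cut} is a tuple $(p,q,n,\gamma)$ with $0\le p<q\le T$, a \emph{normal} $n\in[-1,1]^d$ and $\gamma\ge0$, such that
\[
\ip{n}{y-z_p}\ge\gamma\qquad\text{for all }y\in C_q .
\]
A \emph{chain} is a list of cuts $(p_r,q_r,n_r,\gamma_r)$, $1\le r\le N$, with $q_r\le p_{r+1}$ for $r<N$. Its \emph{value} is $\sum_r\gamma_r$, and the empty chain has value zero. Since $\gamma_r\le\|z_{q_r}-z_{p_r}\|_1$, the value is at most $\ell$. We set
\[
e_r=\|z_{p_{r+1}}-z_{p_r}\|_1\quad(r<N),\qquad e_N=0,
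\]
so that $\sum_re_r\le\ell$. An \emph{$m$-slice} is a subset of $[-1,1]^d$ obtained by fixing $d-m$ coordinates. The other $m$ coordinates are \emph{free}.

The first lemma lets a later normal collect the depths of earlier cuts.

\begin{lemma}\label{lem:transport}
In any chain, for $i\le j$ and $y\in C_{q_j}$,
\[
\ip{n_j}{y-z_{p_i}}\ge\sum_{r=i}^j\gamma_r-\sum_{r=i}^{j-1}\|n_j-n_r\|_\infty\,e_r .
\]
\end{lemma}
\begin{proof}
For $r<j$ we have $z_{p_{r+1}}\in C_{p_{r+1}}\subseteq C_{q_r}$, so $\ip{n_r}{z_{p_{r+1}}-z_{p_r}}\ge\gamma_r$. Hence
\[
\ip{n_j}{z_{p_{r+1}}-z_{p_r}}\ge\gamma_r-\|n_j-n_r\|_\infty e_r .
\]
Sum over $r=i,\dots,j-1$ and add $\ip{n_j}{y-z_{p_j}}\ge\gamma_j$.
\end{proof}

The second lemma is the smoothing step.

\begin{lemma}\label{lem:smooth}
Suppose that a chain of value $V$ has all its normals in an $m$-slice $Q$, where $m\ge1$. Let $\theta>0$. There are a free coordinate $k$ and, for each $c\in[-1,1]$, a chain of value $V(c)$ with normals in $\{n\in Q:(n)_k=c\}$, such that $V(\cdot)$ is a step function and
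\[
\EE_{c\sim\mathrm{Unif}[-1,1]}[V(c)]\ge\frac{\theta}{16m}\,(V-4\theta\ell-H).
\]
\end{lemma}
\begin{proof}
We may assume that the chain is nonempty.

\emph{Grouping.} Put $i_1=1$. Given $i_g$, let $i_{g+1}$ be the first index $r>i_g$ with $\|n_r-n_{i_g}\|_\infty>\theta$, if there is one. This splits the indices into consecutive groups $1,\dots,G$, where group $g$ begins at $i_g$. Two normals in one group differ by at most $2\theta$ in the $\ell_\infty$ norm. Let $V_g$ and $L_g$ be the sums of $\gamma_r$ and $e_r$ over group $g$.

For the last group, Lemma~\ref{lem:transport} gives $\ip{n_N}{y-z_{p_{i_G}}}\ge V_G-2\theta L_G$ for every $y\in C_T$. Taking $y$ nearest to $z_{p_{i_G}}$ shows that $V_G-2\theta L_G\le H$. Therefore the numbers $\beta_g=\frac12(V_g-4\theta L_g)$ satisfy
\begin{equation}\label{eq:beta}
\sum_{g<G}\beta_g\ge\tfrac12(V-4\theta\ell-H).
\end{equation}

\emph{Convex combinations.} Fix $g<G$. Write $i=i_g$, $j=i_{g+1}-1$ and $\rho=\|n_{j+1}-n_i\|_\infty>\theta$. For $i\le r\le j$ we have $\|n_{j+1}-n_r\|_\infty\le\rho+\theta\le2\rho$. For every $y\in C_{q_{j+1}}$, three applications of Lemma~\ref{lem:transport} give
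\[
\ip{n_i}{y-z_{p_i}}\ge0,\qquad
\ip{n_j}{y-z_{p_i}}\ge V_g-2\theta L_g,\qquad
\ip{n_{j+1}}{y-z_{p_i}}\ge-2\rho L_g .
\]
For $0\le\mu\le\theta/\rho$, define the convex combination
\[
v_g(\mu)=\tfrac12n_j+\tfrac{1-\mu}{2}\,n_i+\tfrac{\mu}{2}\,n_{j+1}\in Q .
\]
The three inequalities imply
\[
\ip{v_g(\mu)}{y-z_{p_i}}\ge\tfrac12V_g-\theta L_g-\mu\rho L_g\ge\beta_g .
\]
Thus, when $\beta_g>0$, the tuple $(p_{i_g},q_{i_{g+1}},v_g(\mu),\beta_g)$ is a cut for each such $\mu$.

Choose a coordinate $k_g$ in which $n_{j+1}$ and $n_i$ differ by $\rho$. It is free, because both normals lie in $Q$. As $\mu$ runs over $[0,\theta/\rho]$, coordinate $k_g$ of $v_g(\mu)$ sweeps an interval $J_g\subseteq[-1,1]$ of length $\theta/2$.

\emph{Uniform sampling.} Classify the groups $g<G$ with $\beta_g>0$ by the parity of $g$ and by $k_g$. There are $2m$ classes, some possibly empty. By~\eqref{eq:beta}, one class $\mathcal G$, with coordinate $k$, satisfies
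\[
\sum_{g\in\mathcal G}\beta_g\ge\frac{V-4\theta\ell-H}{4m}.
\]
Given $c$, keep the groups $g\in\mathcal G$ with $c\in J_g$. For each of them, choose $\mu$ so that coordinate $k$ of $v_g(\mu)$ equals $c$. The resulting cuts form a chain. Indeed, if $g<g'$ lie in $\mathcal G$, then $g'\ge g+2$, so $i_{g'}>i_{g+1}$ and $q_{i_{g+1}}\le p_{i_{g'}}$. The value of this chain is
\[
V(c)=\sum_{g\in\mathcal G}\beta_g\mathbf 1\{c\in J_g\}.
\]
Each event $\{c\in J_g\}$ has probability $\theta/4$, and the claim follows.
\end{proof}

\begin{remark}
For a sequence satisfying (B), the original normals may be taken to be normalized negative subgradients of $f$. In the first round, $-v_g(\mu)$ is then a positive multiple of a convex combination of subgradients at points within distance $L_g$ of $z_{p_i}$. This is where the Goldstein subdifferential enters.
\end{remark}

\subsection{Completing the proof}
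Put $h=H/\ell\le1$ and $A=512d$. We prove by induction on $m=0,\dots,d-1$ that
\begin{equation}\label{eq:induction}
\text{every chain with normals in one $m$-slice has value at most }A\,h^{2^{-m}}\ell .
\end{equation}
If $m=0$, all normals coincide. Lemma~\ref{lem:transport}, with $y\in C_T$ nearest to $z_{p_1}$, bounds the value by $H=h\ell$.

Let $m\ge1$, and consider a chain of value $\tau\ell$. If $\tau\le4h$, then~\eqref{eq:induction} holds because $h\le1$. Otherwise, apply Lemma~\ref{lem:smooth} with $\theta=\tau/8$. Some $(m-1)$-slice then contains the normals of a chain of value at least
\[
\frac{\tau}{128m}\Bigl(\tau-\frac\tau2-\frac\tau4\Bigr)\ell=\frac{\tau^2\ell}{512m}\ge\frac{\tau^2\ell}{A}.
\]
The induction hypothesis gives $\tau^2\le A^2h^{2^{-(m-1)}}$, which proves~\eqref{eq:induction}.

Finally, for each $t$ with $z_{t-1}\notin C_t$, Proposition~\ref{prop:basic}(ii) provides a cut $(t-1,t,n_t,\dist(z_{t-1},C_t))$ with $\|n_t\|_\infty=1$. Each such normal lies in one of the $2d$ facets of the cube, and every facet is a $(d-1)$-slice. The cuts assigned to some facet form a chain of value at least $S/(2d)$. Now~\eqref{eq:induction} gives $S\le2dA\,h^\alpha\ell$, which is~\eqref{eq:l1}.\qed

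\section{Proofs of the Lower Bounds}
For integers $m\ge1$ and $N\ge2$, both constructions use
\[
N_k=N^{2^{k-1}},\qquad P_0=1,\qquad P_k=N_1\cdots N_k,\qquad R=N^{2^m}.
\]
For $1\le k\le m$ we have $N_k=NP_{k-1}$ and $N_k^2=NP_k$. Also $R=NP_m$ and $\sum_{k=1}^mN_k^2\le2R$.

\subsection{Proof of Theorem~\ref{thm:sharp}}
Let $m=d-1$, so that $R^\alpha=N$. For integers $0\le i_k<N_k$ and $0\le j<R$, put
\[
z(i,j)=\Bigl(N_1i_1,\ \dots,\ N_mi_m,\ j+\sum_{k=1}^mi_k^2\Bigr).
\]
There are $RP_m=R^2/N$ such points. List them in reflected Gray code order: consecutive index tuples differ by $\pm1$ in one entry, $i_1$ varies fastest, and $j$ varies slowest and increases. Let $C_t$ be the convex hull of the points from position $t$ onward.

The vector $n=(-2i_1/N_1,\dots,-2i_m/N_m,1)$ has $\|n\|_\infty\le2$. For every point $z(i',j')$ listed after $z(i,j)$,
\[
\ip{n}{z(i',j')-z(i,j)}=(j'-j)+\sum_k(i'_k-i_k)^2\ge1 .
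\]
So each point other than the last has $\ell_1$ distance at least $1/2$ from the next set. Hence
\[
S\ge\tfrac12(R^2/N-1)\ge\tfrac14R^{2-\alpha}.
\]
The entry $i_k$ changes at most $RP_m/P_{k-1}=R^2/N_k$ times, and each such step has length at most $3N_k$. The entry $j$ changes fewer than $R$ times, by steps of length one. Therefore $\ell\le3mR^2+R\le3dR^2$. The diameter of the point set is at most $R+2\sum_kN_k^2\le5R$, so $H\le3dR$.

For $\beta\in(\alpha,1]$, these estimates give $S\ge\frac{1}{12d}R^{\beta-\alpha}H^\beta\ell^{1-\beta}$. Let $N\to\infty$ and use the equivalence of norms on $\br^d$.\qed

\subsection{Proof of Theorem~\ref{thm:helix}}
Let $u_k(t)=(\cos(2\pi t/P_k),\sin(2\pi t/P_k))$ and $T=RP_m$. For $0\le t\le T$, define
\[
z_t=\bigl(N_1^2u_1(t),\dots,N_m^2u_m(t),\,2t/P_m\bigr),\qquad n_t=\bigl(-u_1(t),\dots,-u_m(t),\,1\bigr).
\]
We claim that, for every integer $\tau$ with $1\le\tau\le T-t$,
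\begin{equation}\label{eq:helix}
\ip{n_t}{z_{t+\tau}-z_t}=\sum_{k=1}^m2N_k^2\sin^2(\pi\tau/P_k)+\frac{2\tau}{P_m}\ge1 .
\end{equation}
If $\tau\ge P_m/2$, the last term suffices. Otherwise, choose $k\ge1$ with $P_{k-1}/2\le\tau<P_k/2$. Then $\pi/(2N_k)\le\pi\tau/P_k\le\pi/2$, so the $k$-th term is at least $2$.

In one step, the $k$-th pair of coordinates moves by $2N_k^2\sin(\pi/P_k)\le2\pi N$, and the last coordinate moves by at most one. The first pair moves by $2N^2\sin(\pi/N)\ge4N$. Every step therefore has length between $4N$ and $2\pi N\sqrt{m+1}$. The total length is at least $4NT=4R^2$, while the diameter is at most $2\sum_kN_k^2+2R\le6R$.

Put $\epsilon=1/(1+6R\sqrt{m+1})\le1/2$ and
\[
f(x)=\max_{0\le t<T}\epsilon^t\max\{0,\,1-\ip{n_t}{x-z_t}\}.
\]
At $x=z_t$, the terms with smaller index vanish by~\eqref{eq:helix}. Those with larger index are at most $\epsilon^{t+1}(1+6R\sqrt{m+1})=\epsilon^t$. Thus, for $t<T$, we have $f(z_t)=\epsilon^t$ and $w^t=-\epsilon^tn_t\in\partial f(z_t)$. Also $f(z_T)=0=\min f$. Since $\sigma=1/(4\pi(m+1)N)$,
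\[
f(z_t)-f(z_{t+1})\ge\tfrac12\epsilon^t\ge\sigma\|w^t\|\,\|z_{t+1}-z_t\| .
\]
The sequence $z_0,\dots,z_T,z_T,\dots$ satisfies (B), and its length is at least $\frac23R$ times its diameter.\qed

\section{Missing Proofs for Descent Methods}\label{app:descent}
\subsection{Technical lemmas}
The first lemma converts Theorem~\ref{thm:depth} into a bound on length.

\begin{lemma}\label{lem:finite}
If a nested path satisfies $\ell\le\kappa S+r$ with $\kappa>0$ and $r\ge0$, then $\ell\le\max\{2r,\Gamma_d(\kappa)H\}$.
\end{lemma}
\begin{proof}
If $\ell>2r$, then $\ell\le2\kappa S\le2048d^3\kappa H^\alpha\ell^{1-\alpha}$. Solve for $\ell$.
\end{proof}

The second lemma handles infinite paths without assuming that they are bounded. We write $\ell_T$ and $S_T$ for the length and total depth of the first $T$ steps.

\begin{lemma}\label{lem:infinite}
Let $C_0\supseteq C_1\supseteq\cdots$ be closed convex sets with nonempty intersection $C_\infty$, and let $z_t\in C_t$. If $\ell_T\le\kappa S_T+r$ for all $T$, then
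\[
\sum_{t\ge1}\|z_t-z_{t-1}\|\le\max\Bigl\{2r,\ \Gamma_d(\kappa)\sup_t\dist(z_t,C_\infty)\Bigr\}<\infty .
\]
\end{lemma}
\begin{proof}
Since $C_\infty\subseteq C_T$, Lemma~\ref{lem:finite} gives
\begin{equation}\label{eq:prefix}
\ell_T\le\max\Bigl\{2r,\ \Gamma_d(\kappa)\max_{t\le T}\dist(z_t,C_\infty)\Bigr\}.
\end{equation}
We claim that for each $\eta>0$ there is $c_\eta\ge0$ such that $\dist(z_t,C_\infty)\le\eta\|z_t-z_0\|+c_\eta$ for all $t$.

Suppose not. Then there is a subsequence with $\dist(z_{t_j},C_\infty)>\eta\|z_{t_j}-z_0\|+j$, and in particular $\|z_{t_j}\|\to\infty$. Fix $y\in C_\infty$. After passing to a further subsequence, the unit vectors $u_j=(z_{t_j}-y)/\|z_{t_j}-y\|$ converge to some $u$. For fixed $t$ and $\mu>0$, convexity gives $y+\mu u_j\in C_t$ for all large $j$. By closedness, $y+\mu u\in C_\infty$ for every $\mu>0$. It follows that
\[
\dist(z_{t_j},C_\infty)\le\|z_{t_j}-y\|\,\|u_j-u\|=o(\|z_{t_j}\|),
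\]
a contradiction.

Take $\eta=1/(2\Gamma_d(\kappa))$. Since $\|z_t-z_0\|\le\ell_T$ for $t\le T$, inequality~\eqref{eq:prefix} yields $\ell_T\le2r+\ell_T/2+\Gamma_d(\kappa)c_\eta$. The lengths are therefore bounded, and so is the sequence. Letting $T\to\infty$ in~\eqref{eq:prefix} gives the stated estimate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:descent}}
Under either condition, $f(x^k)$ is nonincreasing. The sets $C_k=\{x:f(x)\le f(x^k)\}$ are therefore nested. They are closed and convex, and they all contain $X^\star$. Put $z_k=x^k$ and $D_k=\dist(x^{k-1},C_k)$.

For $w\in\partial f(x^k)$ and $y\in C_{k+1}$, convexity gives $f(x^k)-f(x^{k+1})\le f(x^k)-f(y)\le\ip{w}{x^k-y}$. Hence
\begin{equation}\label{eq:depthf}
f(x^k)-f(x^{k+1})\le\|w\|_*D_{k+1}.
\end{equation}
Under (B), this implies $\sigma\|x^{k+1}-x^k\|\le D_{k+1}$. So $\ell_T\le S_T/\sigma$, and Lemma~\ref{lem:infinite} proves finite length and (ii).

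Under (A), inequality~\eqref{eq:depthf} gives $as_{k+1}^2\le bs_kD_{k+1}$ for $k\ge1$. As in \citet{Attouch-2013}, the arithmetic--geometric mean inequality turns this into $2s_{k+1}\le s_k+(b/a)D_{k+1}$. Summing over $k=1,\dots,T-1$ gives
\[
\ell_T\le\sum_{k=1}^Ts_k\le2s_1+\frac ba\,S_T .
\]
Lemma~\ref{lem:infinite} proves finite length and the bound in (i). Since $S_T\le\ell_T$, the same display shows that $\sum_ks_k<\infty$, so $w^k\to0$. Let $x^\infty$ be the limit of the sequence and let $x^\star\in X^\star$. Lower semicontinuity and convexity give
\[
f(x^\infty)\le\liminf_kf(x^k)\le f(x^\star)+\lim_k\ip{w^k}{x^k-x^\star}=f(x^\star).
\]
Thus $x^\infty$ is a minimizer.\qed

\subsection{Proofs of Corollaries~\ref{cor:block} and~\ref{cor:line}}
For Corollary~\ref{cor:block}, write $i=i_t$ and $\Delta_t=x_i^{t+1}-x_i^t$. The optimality condition for the update is
\begin{equation}\label{eq:opt}
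-\nabla_ig(x^t)-M_t\Delta_t\in\partial h_i(x_i^{t+1}).
\end{equation}
Convexity of $h_i$ and block smoothness of $g$ then give
\[
f(x^{t+1})\le f(x^t)-\ip{M_t\Delta_t}{\Delta_t}+\tfrac{L_i}2\|\Delta_t\|^2\le f(x^t)-a_0\|\Delta_t\|^2 .
\]
Let $y^k=x^{kP}$ and $s_k=\sum_{t=(k-1)P}^{kP-1}\|\Delta_t\|\ge\|y^k-y^{k-1}\|$. By the Cauchy--Schwarz inequality,
\[
f(y^k)+(a_0/P)s_k^2\le f(y^{k-1}).
\]
For each block $i$, let $t$ be its last update among the iterations $(k-1)P,\dots,kP-1$. Then $y^k_i=x^{t+1}_i$, and~\eqref{eq:opt} shows that
\[
w^k_i=\nabla_ig(y^k)-\nabla_ig(x^t)-M_t\Delta_t\in\nabla_ig(y^k)+\partial h_i(y_i^k).
\]
Each $w_i^k$ has norm at most $(L+M)s_k$. So $w^k\in\partial f(y^k)$ and $\|w^k\|\le\sqrt B(L+M)s_k$, which means that $(y^k)$ satisfies (A). By Theorem~\ref{thm:descent}(i), $y^k$ converges to a minimizer and $\sum_t\|\Delta_t\|=\sum_ks_k<\infty$. The full sequence therefore has finite length and the same limit.

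For Corollary~\ref{cor:line}, the two hypotheses imply (B) with $\sigma=c_1c_2$, so the length is finite. If $\|v^k\|\ge c_3\|\nabla f(x^k)\|_*$, then $\nabla f(x^k)\to0$. The last display in the proof of Theorem~\ref{thm:descent} then shows that the limit is a minimizer.

It remains to check the two examples that follow the corollary. Steepest descent takes $v^k=-\eta\|\nabla f(x^k)\|_*u^k$, where $\|u^k\|=1$ and $\ip{\nabla f(x^k)}{u^k}=\|\nabla f(x^k)\|_*$. By smoothness, the hypotheses hold with
\[
(c_1,c_2,c_3)=(1,\ 1-L\eta/2,\ \eta).
\]
For inexact gradients, we have $\ip{\nabla f(x^k)}{g^k}\ge(1-\rho)\|\nabla f(x^k)\|^2$, and $\|g^k\|$ lies between $(1-\rho)\|\nabla f(x^k)\|$ and $(1+\rho)\|\nabla f(x^k)\|$. The bound on $\eta$ gives $L\eta\|g^k\|^2\le\ip{\nabla f(x^k)}{g^k}$. By smoothness, the hypotheses hold with
\[
(c_1,c_2,c_3)=\Bigl(\frac{1-\rho}{1+\rho},\ \frac12,\ \eta(1-\rho)\Bigr).
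\]
This proves both corollaries and the two examples.\qed

\section{Proof of Theorem~\ref{thm:wfa}}
By induction, each $W_t$ is finite, convex and $1$-Lipschitz, and $W_t(x)\ge W_{t-1}(x)\ge\|x\|$ for $t\ge1$. In particular, all the minima involved are attained. Put
\[
\omega_t=W_t(x_t),\qquad s_t=\|x_t-x_{t-1}\|,\qquad e_t=\omega_t-\omega_{t-1}+\lambda s_t .
\]

\emph{Cost of the algorithm.} Let $\nu_t$ be the minimum value in~\eqref{eq:wfa}. Since $\lambda<1$, for all $x$ and $y$,
\[
W_{t-1}(y)+f_t(y)+\|x-y\|+\lambda\|x-x_{t-1}\|\ge W_{t-1}(y)+f_t(y)+\lambda\|y-x_{t-1}\|\ge\nu_t .
\]
Minimizing over $y$ gives $W_t(x)+\lambda\|x-x_{t-1}\|\ge\nu_t$. At $x=x_t$ this forces $\omega_t=W_{t-1}(x_t)+f_t(x_t)$ and $\nu_t=\omega_t+\lambda s_t$. Consequently, for all $x$,
\begin{equation}\label{eq:stable}
W_t(x)+\lambda\|x-x_{t-1}\|\ge\omega_t+\lambda s_t,\qquad W_t(x)+\lambda\|x-x_t\|\ge\omega_t .
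\end{equation}
The second inequality follows from the first, and it also holds for $t=0$. Applying it at time $t-1$ gives
\[
0\le f_t(x_t)=\omega_t-W_{t-1}(x_t)\le e_t .
\]
Let $E=\sum_te_t=\omega_T+\lambda\sum_ts_t$. Then $\sum_tf_t(x_t)\le E$ and $\sum_ts_t\le E/\lambda$, so the total cost is at most $2E/\lambda$.

\emph{A nested path.} Give $\br^{d+1}$ the norm $\lambda\|x\|+|u|$. Let $C_t$ be the epigraph of $W_t$, and let $z_t=(x_t,\omega_t)$. For $(x,u)\in C_t$, the first inequality in~\eqref{eq:stable} gives
\[
\lambda\|x-x_{t-1}\|+|u-\omega_{t-1}|\ge e_t .
\]
Hence $S\ge E$. Since $|\omega_t-\omega_{t-1}|\le e_t+\lambda s_t$, we also have $\ell\le\sum_t(e_t+2\lambda s_t)\le3E\le3S$. Lemma~\ref{lem:finite} now yields
\[
E\le S\le\ell\le\Gamma_{d+1}(3)\,H .
\]

\emph{The gap.} Let $x^\star$ minimize $W_T$, so that $\|x^\star\|\le\OPT$. The second inequality in~\eqref{eq:stable} gives
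\[
\|x_t\|\le\omega_t\le W_t(x^\star)+\lambda\|x_t-x^\star\|\le\OPT+\lambda\|x_t-x^\star\| .
\]
Therefore $\|x_t-x^\star\|\le2\OPT/(1-\lambda)$. The point $(x^\star,\max\{\omega_t,\OPT\})$ belongs to $C_T$, so
\[
H\le\frac{2\lambda}{1-\lambda}\,\OPT+\OPT\le\frac{2}{1-\lambda}\,\OPT .
\]
Combining the three estimates bounds the total cost by $4\Gamma_{d+1}(3)\,\OPT/(\lambda(1-\lambda))$.\qed

\end{document}
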